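\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{lmodern}
\usepackage[colorlinks=true, urlcolor=blue, citecolor=blue, linkcolor=blue]{hyperref}
\calclayout
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\msc}{\mathrm{mscal}}
\newcommand{\UW}{\mathrm{UW}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ee}{\mathfrak{e}}
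\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title{Urysohn width and the Euclidean volume of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete Riemannian $n$-manifold whose balls have uniformly less than Euclidean volume at two well separated scales has bounded Urysohn $(n-1)$-width. Gromov conjectured in 1986 that a manifold of infinite width contains balls of at least Euclidean volume. We deduce this for all sufficiently large radii, and for every radius if the volume growth exponent is less than $n+1$. The proof combines (1) a lower bound on the Sobolev energy of essential maps out of a manifold with sub-Euclidean unit balls, and (2) a construction of maps to $n$-dimensional complexes whose energy is controlled by volume alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

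\subsection{Background and motivation}

\begin{definition}[Urysohn width]
The \emph{Urysohn $k$-width} $\UW_k(X)$ of a metric space $X$ is the infimum of the numbers $D$ for which $X$ maps continuously to a simplicial complex of dimension at most $k$ with all fibers of diameter at most $D$.
\end{definition}

Throughout, $M$ is a complete connected Riemannian manifold without boundary, of dimension $n\geq 2$, and $\omega_n$ is the volume of the Euclidean unit $n$-ball. We write
$$V_M(r)=\sup_{x\in M}\vol B_r(x).$$

\begin{definition}[Macroscopic scalar curvature \cite{Gu10,ABG,KS}]
Lift $x\in M$ to the universal cover of $B_{2r}(x)$ and take the $r$-ball about the lift. The \emph{macroscopic scalar curvature} $\msc(x;r)$ is the scalar curvature of the simply connected space form whose $r$-balls have the same volume as this ball.
\end{definition}

The lifted ball maps onto $B_r(x)$. Hence $\msc(\cdot\,;r)\geq 0$ implies $V_M(r)\leq\omega_nr^n$, and $\msc(\cdot\,;r)\geq\sigma r^{-2}>0$ implies $V_M(r)\leq(1-\delta)\omega_nr^n$ for some $\delta=\delta(n,\sigma)>0$.

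Gromov predicted that a positive lower bound on the ordinary scalar curvature bounds $\UW_{n-2}$, and a proof for $n\geq4$ has recently appeared in \cite{OAI}. Alpert, Balitskiy and Guth \cite{ABG} proposed the same statement for macroscopic scalar curvature. Kumar and Sen \cite{KS} disproved it for $n\geq4$. What survives at a macroscopic scale is therefore a question about codimension one, and here there is an old conjecture of Gromov \cite{Gr86}; see also \cite{Gu10} and \cite[Conjecture 1.1]{KZ}.

\begin{conjecture}[Gromov]\label{conj}
If $\UW_{n-1}(M)=\infty$, then $V_M(r)\geq\omega_nr^n$ for every $r>0$.
\end{conjecture}

Uniformly contractible manifolds, such as universal covers of closed aspherical manifolds, have infinite $(n-1)$-width \cite{Gr83,Gr86}. For the universal cover of a torus, Conjecture \ref{conj} is known as the \emph{generalized Geroch conjecture} \cite{Gu10}. The main evidence is the following theorem \cite{Gu17}, which builds on \cite{Gu11}; see \cite{Pa20,Na} for other proofs.

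\begin{theorem}[Guth]\label{thm-guth}
There is $\varepsilon_n>0$ such that $V_M(r)\leq\varepsilon_nr^n$ implies $\UW_{n-1}(M)\leq r$.
\end{theorem}

The constant $\varepsilon_n$ is much smaller than $\omega_n$, so this theorem requires the macroscopic scalar curvature to be \emph{large}. Conjecture \ref{conj} only requires it to be \emph{positive}. The difference matters: the sharp constant detects the sign of the scalar curvature as $r\to0$, whereas no smaller constant does.

\begin{exam}\label{eg}
Euclidean space has infinite width, so the constant $\omega_n$ cannot be increased. A round sphere of radius $\rho\gg r$ has $V_M(r)=(1-\delta)\omega_nr^n$ with $\delta\sim(r/\rho)^2$, and width comparable to $\rho$. Thus any width bound must depend on the deficit $\delta$.
\end{exam}

\subsection{Main results}

Our main theorem reaches the Euclidean constant. The price is a weak volume bound at one further scale.

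\begin{theorema}[Theorem \ref{thm-final}]\label{thm-A}
Let $n\geq2$, $0<\delta<1$ and $\beta<n+1$. There is $\Lambda=\Lambda(n,\delta,\beta)$ with the following property. If $r>0$ and $R\geq\Lambda r$ satisfy
$$V_M(r)\leq(1-\delta)\,\omega_nr^n,\qquad V_M(R)\leq\omega_nr^n\,(R/r)^\beta,$$
then $\UW_{n-1}(M)\leq R$.
\end{theorema}

Nothing is assumed about curvature, topology, or any radius other than $r$ and $R$. With $\beta=n$ we obtain
\begin{equation}\label{eq-msc}
\msc(\cdot\,;r)\geq\sigma r^{-2}>0,\quad \msc(\cdot\,;R)\geq0\quad\Longrightarrow\quad \UW_{n-1}(M)\leq R
\end{equation}
whenever $R\geq\Lambda(n,\sigma)\,r$. The same case shows that in any $M$, the radii $r<\UW_{n-1}(M)$ with $V_M(r)\leq(1-\delta)\omega_nr^n$ all lie within a factor $\Lambda(n,\delta,n)$ of one another.

\begin{remark}
For $n\geq4$ the codimension in \eqref{eq-msc} is optimal. The circle bundles of Kumar and Sen satisfy both hypotheses once their fibers are short enough, by \cite[Theorem C]{KS} applied at each of the two scales. Their $(n-2)$-widths are unbounded.
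\end{remark}

For Gromov's conjecture we get the following.

\begin{theorema}[Theorem \ref{thm-gromov}]\label{thm-B}
Suppose that $\UW_{n-1}(M)=\infty$.
\begin{enumerate}
\item $V_M(r)\geq\omega_nr^n$ for all sufficiently large $r$.
\item If $\liminf_{R\to\infty}\log V_M(R)/\log R<n+1$, then $V_M(r)\geq\omega_nr^n$ for every $r>0$.
\end{enumerate}
\end{theorema}

Part (2) includes the generalized Geroch conjecture in every dimension; see Corollary \ref{cor-geroch}.

Two results go into Theorem \ref{thm-A}, one for each scale. By a \emph{domain} we mean a compact codimension zero submanifold $X\subset M$ with smooth boundary. For a vector valued map $\kappa=(\kappa_j)$ we put $|\nabla\kappa|=\sum_j|\nabla\kappa_j|$.

\begin{definition}
A map $\kappa:X\to\RR^n$ has a \emph{stable zero} if every continuous $\kappa':X\to\RR^n$ with $\sup|\kappa'-\kappa|<1$ vanishes somewhere.
\end{definition}

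On Euclidean balls of radius $L$, the map $x\mapsto x/L$ has a stable zero, and its $L^p$ energy tends to zero as $L\to\infty$ when $p>n$. The first result says that any uniform deficit in the volume of unit balls rules this out.

\begin{theorema}[Theorem \ref{thm-gap}]\label{thm-C}
Suppose $V_M(1)\leq\lambda^n\omega_n$ with $0<\lambda<1$. If a smooth map $\kappa:X\to\RR^n$ on a domain of $M$ has a stable zero, then $\|\nabla\kappa\|_{L^p(X)}\geq(1-\lambda)/2$ for all $p\in[n,n+1]$.
\end{theorema}

The second result supplies maps to which Theorem \ref{thm-C} can be applied.

\begin{theorema}[Theorem \ref{thm-pou}]\label{thm-D}
Let $n<p<n+1$, $0<\alpha<1$ and $\ell>0$, and suppose $V_M(7\ell)<\infty$. There are a locally finite family of closed balls $B_j$ of radius $2\ell$ and a partition of unity $\chi=(\chi_j)$ by continuous $W^{1,p}$ functions supported in the $B_j$, such that at most $n+1$ of the $\chi_j$ are nonzero at any point, and for all $j$,
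\begin{equation}\label{eq-pou}
\int_{B_j}|\nabla\chi|^p(y)\,\big(\vol B_{\ell/2}(y)\big)^\alpha\,dy\leq C(n,p,\alpha)\,\ell^{-p}\,V_M(7\ell)^{1+\alpha}.
\end{equation}
\end{theorema}

Such a partition of unity maps $M$ to an $n$-dimensional complex. Under the hypotheses of Theorem \ref{thm-A} the energy over each $n$-simplex is too small for a stable zero, so the map can be pushed into the $(n-1)$-skeleton.

\subsection{Comparison with previous work}

Burago and Ivanov \cite{BI} proved that the universal cover of a Riemannian torus has at least Euclidean volume growth in the limit $r\to\infty$. At a fixed radius, Chodosh and Vikman \cite{CV} recently presented a proof of the generalized Geroch conjecture for $n=2$, based on uniformization. Kong and Zhu \cite{KZ} showed that under nonnegative Ricci curvature a deficit in the volume of unit balls forces volume growth of order at most $n-1$. For general manifolds of infinite width, the lower bounds for $V_M(r)$ in \cite{Gu17,Pa20,Na} have non-sharp constants. The theorem of \cite{OAI} has a stronger conclusion than ours under a pointwise curvature hypothesis, and neither theorem implies the other.

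We do not prove Conjecture \ref{conj} in full. It remains open for manifolds with $V_M(R)\geq R^{n+1-o(1)}$, at radii below a threshold depending on the manifold. Our method detects width through maps to $\RR^n$, and Guth's surfaces of large width and small hypersphericity \cite{Gu05} suggest that this case needs a different idea.

\par\medskip\noindent{\bf Sources of the method.} The slicing argument in Section \ref{sec-slice} is a finite-dimensional analogue of Schoen--Yau descent \cite{SY}, combined with the Knothe--Gromov proof of the isoperimetric inequality \cite{Kn,GrK}. It produces a weight on $M$, which plays the part of the conformal factor in \cite{CV}. Section \ref{sec-pou} uses exponential clocks, as in the graph decompositions of \cite{MPX}, and a variant of the Lov\'asz local lemma \cite{EL}. Theorem \ref{thm-D} is a counterpart, without bounded geometry, of Papasoglu's theorem that graphs of growth exponent less than $n+1$ have asymptotic dimension at most $n$ \cite{Pa23}. Bernshteyn and Yu \cite{BY} used the local lemma in that setting.

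\subsection{Organization}
Section \ref{sec-slice} derives a weighted Sobolev inequality with the Euclidean constant from a stable zero. Section \ref{sec-radii} turns that inequality into a statement about volumes of balls and proves Theorem \ref{thm-C}. Section \ref{sec-pou} proves Theorem \ref{thm-D}. Theorems \ref{thm-A} and \ref{thm-B} are deduced in Section \ref{sec-main}. Appendix \ref{sec-app} contains the version of the local lemma that we need.

\section{Slicing and a weighted Sobolev inequality}\label{sec-slice}

Integrals with no measure indicated are taken with respect to Riemannian volume. We write $c_n=n\omega_n^{1/n}$ for the Euclidean isoperimetric constant, and set $\omega_0=1$. Comparing the unit ball with a cube and a cross-polytope gives $\omega_n\leq2^n$ and $c_n\geq2$.

\subsection{The slicing lemma}
We work with affine functions so that no regularity theory is needed. A \emph{polytopal $n$-space} is a finite disjoint union of compact convex $n$-dimensional polytopes, each carrying a smooth Riemannian metric. A function on it is \emph{affine} if it is affine on each polytope.

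\begin{lemma}\label{lem-slice}
Let $P$ be a polytopal $n$-space, $n\geq1$, and let $\kappa:P\to\RR^n$ be affine. Let $f_1,\dots,f_m$ be positive affine functions, and let $q_1,\dots,q_m$ be positive continuous functions with $\int_Pq_i<\omega_n$. Suppose that
\begin{equation}\label{eq-margin}
\sum_i\big(nf_iq_i^{1/n}-|\nabla f_i|\big)>|\nabla\kappa|\quad\text{on }P.
\end{equation}
Then there are vectors $v_i\in\RR^n$ with $|v_i|\leq1$ such that $\kappa+\sum_if_iv_i$ has no zero on $P$.
\end{lemma}

\begin{proof}
We use induction on $n$, choosing the first coordinates of the $v_i$ first.

\step{1} For $\xi\in[-1,1]^m$ and $u\in[-1,1]$ put
$$F_\xi=\kappa_1+\sum_i\xi_if_i,\qquad G_i(\xi)=\int_{\{F_\xi>0\}}q_i,\qquad Q(u)=\omega_{n-1}\int_{-1}^u(1-z^2)^{\frac{n-1}2}dz.$$
The function $Q$ is an increasing bijection onto $[0,\omega_n]$. For $0<t<\min_i(\omega_n-\int q_i)$, the map
$$\xi\longmapsto\big(Q^{-1}(G_i(\xi)+t)\big)_i$$
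sends $[-1,1]^m$ into $(-1,1)^m$ and preserves the coordinatewise order. By the Knaster--Tarski theorem it has a least fixed point $\xi(t)$, and $\xi(t)$ is nondecreasing in $t$. The identity
\begin{equation}\label{eq-fixed}
Q(\xi_i(t))=G_i(\xi(t))+t
\end{equation}
shows that each $\xi_i(t)$ is in fact strictly increasing. So each vertex of $P$ is a zero of $F_{\xi(t)}$ for at most one $t$.

Choose $t$ such that no vertex is a zero and all the $\xi_i$ are differentiable at $t$. Write $\xi_i=\xi_i(t)$, $\eta_i=\xi_i'(t)\geq0$, $\rho_i=(1-\xi_i^2)^{1/2}$ and $F=F_{\xi(t)}$. Then $\Sigma=\{F=0\}$ is a polytopal $(n-1)$-space, possibly empty, and $\nabla F\neq0$ along it. When $n=1$ it is a finite set with counting measure. Near $\xi$ the functions $G_i$ are $C^1$, and $\partial_jG_i(\xi)=\int_\Sigma q_if_j/|\nabla F|$. Differentiating \eqref{eq-fixed} gives
$$\omega_{n-1}\rho_i^{n-1}\eta_i=1+\int_\Sigma q_i\varphi,\qquad\text{where}\quad\varphi=\frac{\sum_jf_j\eta_j}{|\nabla F|}.$$
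In particular $\eta_i>0$ and $\varphi>0$. On $\Sigma$ define
$$\bar f_i=\rho_if_i,\qquad \bar q_i=\frac{q_i\varphi}{\rho_i^{n-1}\eta_i}.$$
Then $\int_\Sigma\bar q_i<\omega_{n-1}$.

\step{2} Let $N=\nabla F/|\nabla F|$. By Cauchy--Schwarz, $|\nabla f_i|\geq\xi_i\partial_Nf_i+\rho_i|\nabla^\Sigma f_i|$. Summing, we get on $\Sigma$
\begin{equation}\label{eq-split}
|\nabla\kappa_1|+\sum_i|\nabla f_i|\ \geq\ |\nabla F|+\sum_i|\nabla^\Sigma\bar f_i|\ =\ \sum_if_i\frac{\eta_i}\varphi+\sum_i|\nabla^\Sigma\bar f_i|.
\end{equation}

If $n=1$, then $\bar q_i<1$ at each point of $\Sigma$, which means $\eta_i/\varphi>q_i$. Then \eqref{eq-split} contradicts \eqref{eq-margin}. So $\Sigma$ is empty, and we take $v_i=\xi_i$.

If $n\geq2$, the inequality of arithmetic and geometric means gives
$$\frac{\eta_i}\varphi+(n-1)\rho_i\bar q_i^{\,1/(n-1)}\geq nq_i^{1/n}.$$
Together with \eqref{eq-margin} and \eqref{eq-split}, this yields
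$$\sum_i\Big((n-1)\bar f_i\bar q_i^{\,1/(n-1)}-|\nabla^\Sigma\bar f_i|\Big)>\sum_{j\geq2}|\nabla^\Sigma\kappa_j|.$$
By induction there are $\bar v_i\in\RR^{n-1}$ with $|\bar v_i|\leq1$ such that $(\kappa_2,\dots,\kappa_n)+\sum_i\bar f_i\bar v_i$ has no zero on $\Sigma$. The vectors $v_i=(\xi_i,\rho_i\bar v_i)$ have the required property.
\end{proof}

\subsection{Sobolev pairs}

\begin{definition}
A \emph{Sobolev pair} on a domain $X$ consists of a nonzero function $w\geq0$ in $L^{n/(n-1)}(X)$ and a finite positive Borel measure $\ee$ on $X$, such that every smooth $f\geq0$ on $X$ satisfies
\begin{equation}\label{eq-sob}
c_n\|fw\|_{L^{n/(n-1)}(X)}\leq\int_X|\nabla f|\,w+\int_Xf\,d\ee.
\end{equation}
\end{definition}

No boundary condition is imposed on $f$. The inequality extends to Lipschitz $f\geq0$, since such a function is a uniform limit of smooth nonnegative functions whose gradients converge boundedly almost everywhere.

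\begin{prop}\label{prop-pair}
If a smooth map $\kappa:X\to\RR^n$ has a stable zero, then $X$ carries a Sobolev pair with $\ee(X)\leq\int_X|\nabla\kappa|\,w$.
\end{prop}

\begin{proof}
Consider finite lists $(f_i,q_i)$ with $f_i\geq0$ smooth, $q_i\geq0$ continuous and $\int_Xq_i\leq\omega_n$. The pairs of functions
$$\Big(\sum_i\big(nf_iq_i^{1/n}-|\nabla f_i|\big),\ \sum_if_i\Big)$$
form a convex cone $\mathcal K\subset C(X)\times C(X)$. We claim that $\mathcal K$ misses the open convex set
$$\mathcal O=\{(u,z):u>|\nabla\kappa|,\ z<1\}.$$

Suppose some list gives a point of $\mathcal O$. After a small perturbation, $f_i>0$, $q_i>0$ and $\int q_i<\omega_n$. Triangulate $X$ smoothly. On suitable fine subdivisions, the simplexwise affine interpolants $\hat f_i,\hat\kappa$ of $f_i,\kappa$ are arbitrarily $C^1$-close to them on each simplex \cite[Sections 9--10]{Mu}. We may therefore assume that $\hat f_i,q_i,\hat\kappa$ satisfy \eqref{eq-margin} on the disjoint union of the $n$-simplices, and that $|\hat\kappa-\kappa|+\sum\hat f_i<1$. Lemma \ref{lem-slice} gives a continuous map $\hat\kappa+\sum\hat f_iv_i$ without zeros, at distance less than $1$ from $\kappa$. This contradiction proves the claim.

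By the Hahn--Banach theorem there are signed measures $\nu,\ee$, not both zero, such that $\int u\,d\nu-\int z\,d\ee$ is nonpositive on $\mathcal K$ and nonnegative on $\mathcal O$. The second property forces $\nu\geq0$, $\ee\geq0$ and $\ee(X)\leq\int|\nabla\kappa|\,d\nu$. In particular $\nu\neq0$. The first property says that
$$n\int fq^{1/n}\,d\nu\leq\int|\nabla f|\,d\nu+\int f\,d\ee\qquad\text{whenever }\int q\leq\omega_n.$$
With $f=1$ this shows that $\nu$ is a bounded functional on $L^n(X)$, so $\nu$ has a density $w\in L^{n/(n-1)}(X)$. Taking the supremum over $q$ gives \eqref{eq-sob}.
\end{proof}

\section{Variable radii and volumes of balls}\label{sec-radii}

If $w$ were constant and $\ee$ were absent, we could integrate \eqref{eq-sob} over concentric balls and obtain Euclidean volume growth. But we have no control on the oscillation of $w$. We therefore use many centers $x_i$ at once, together with sets of the form
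$$\{y:\dist(x_i,y)<s(y)\},$$
in which the radius depends on the point $y$. Both the function $s$ and the multiplicities $a_i$ of these sets will be chosen by a variational problem.

\begin{prop}\label{prop-radii}
Suppose $V_M(1)\leq\lambda^n\omega_n$ with $0<\lambda<1$. Then every Sobolev pair on a domain $X\subset M$ satisfies
$$4\,\ee(X)\geq c_n(1-\lambda)\,\|w\|_{L^{(n+1)/n}(X)}.$$
\end{prop}

\begin{proof}
Multiply $w$ and $\ee$ by the same constant so that $d\mu=w^{1+1/n}\,dy$ is a probability measure on $X$. Suppose the conclusion fails. Then we can choose $0<b<c_n$ and $\rho>0$ with
\begin{equation}\label{eq-b}
c_n\lambda+4\,\ee(X)<b(1-2\rho).
\end{equation}
Fix points $x_1,\dots,x_m$ whose $\rho$-balls cover $X$, and let $d_i=\dist(x_i,\cdot)$. For $\varepsilon>0$ let
$$h(t)=\frac1{1+e^{-t/\varepsilon}},\qquad\text{so that}\quad\varepsilon h'=h(1-h).$$
We will let $\varepsilon\to0$, keeping all previous choices fixed. Put $v=\max_i\int_Xh(1-d_i)$. Distance spheres have measure zero, so $\limsup_{\varepsilon\to0}v\leq\lambda^n\omega_n$. In particular we may assume $v\leq2^n$.

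\step{1} \emph{Choosing the multiplicities.} Let $\mathcal S$ be the set of $1$-Lipschitz functions $s:M\to(-\infty,1]$. For $s\in\mathcal S$ and $a\in[0,\infty)^m$ define
$$H_i=h(s-d_i),\qquad U=\sum_ia_iH_i,\qquad\Theta=U^{\frac n{n+1}},\qquad\psi=1+\frac{|\nabla s|^2}{2n},$$
and
$$\Phi(s,a)=(n+1)\int_Xw\,\psi\,U^{\frac1{n+1}}-\sum_i(a_i+\varepsilon a_i^2).$$
As a function of $a$, this is strictly concave, tends to $-\infty$ at infinity, and is positive for small $a\neq0$. So it has a unique maximizer $a(s)\neq0$, and the maximum $\Phi(s)$ is positive. At the maximizer $U>0$ everywhere, and
\begin{equation}\label{eq-kkt}
\int_X\frac{w\psi H_i}\Theta\leq1+2\varepsilon a_i,\qquad\text{with equality if }a_i>0.
\end{equation}
Let $A=\sum a_i$, so that $\int_XU\leq vA$. Multiply \eqref{eq-kkt} by $a_i$, sum, and apply H\"older's inequality:
$$A\leq\int_Xw\psi U^{\frac1{n+1}}\leq\tfrac54(vA)^{\frac1{n+1}}.$$
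Hence $A\leq(5/4)^{3/2}v^{1/n}\leq4$. At the maximizer we therefore have
\begin{equation}\label{eq-bounds}
U\leq4,\qquad\Theta\leq4,\qquad U\leq2\Theta,\qquad\int_X\frac{wH_i}\Theta\leq1+8\varepsilon.
\end{equation}
For the constant function $s=1$, H\"older's inequality also gives
\begin{equation}\label{eq-top}
\Phi(1)\leq\max_{A\geq0}\big((n+1)(vA)^{\frac1{n+1}}-A\big)=nv^{1/n}.
\end{equation}

\step{2} \emph{Choosing the radius function.} For $s\in\mathcal S$ set
$$\mathcal L(s)=\Phi(s)-b\int_Xs_+\,d\mu+2\int_X(1+s)_+\,d\ee.$$
By \eqref{eq-b} and \eqref{eq-top}, $\mathcal L(1)<-2b\rho$ for small $\varepsilon$. A function with $\mathcal L(s)<0$ is positive somewhere on $X$. So a minimizing sequence has a locally uniformly convergent subsequence, along which the gradients converge weak-$*$. Each $\Phi(\cdot,a)$ is lower semicontinuous under this convergence, because $\psi$ is convex in $\nabla s$. The same is then true of the supremum $\Phi$, and of $\mathcal L$.

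Thus $\mathcal L$ has a minimizer. From now on $s$ denotes this minimizer and $a=a(s)$. Since $\mathcal L(s)<-2b\rho$, we have $\int s_+\,d\mu>2\rho$. As $s\leq1$, it follows that
\begin{equation}\label{eq-mass}
\mu\{s>\rho\}>\rho.
\end{equation}

\step{3} \emph{Shrinking the radii.} Put $p_i=a_ih'(s-d_i)$ and $P=\sum p_i$. Then, almost everywhere,
$$\nabla U=\sum_ip_i(\nabla s-\nabla d_i),\qquad\varepsilon P=U-\sum_ia_iH_i^2.$$
Consider $s_t=s-t\Theta$ for $t\geq0$. Its gradient is
$$\nabla s_t=\nabla s-\tfrac{tn}{n+1}\,U^{-\frac1{n+1}}\sum_ip_i(\nabla s-\nabla d_i).$$
Since $U^{-1/(n+1)}P\leq4/\varepsilon$, for small $t$ this is a convex combination of $\nabla s$ and the $\nabla d_i$. Hence $s_t\in\mathcal S$. Direct differentiation gives
$$\frac d{dt}\Big|_{t=0}\Phi(s_t,a)=-\int_Xw\big(\psi P+\langle\nabla s,\nabla U\rangle\big)\leq-\int_XwJ,\qquad J:=P+\langle\nabla s,\nabla U\rangle.$$
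The maximizers $a(s_t)$ are bounded, and they converge to $a$ as $t\to0$ by uniqueness. Moreover $\partial_t\Phi(s_t,a')$ is continuous in $(t,a')$ near $(0,a)$, because $U$ is bounded away from zero on $X$. Therefore
$$\Phi(s_t)-\Phi(s)\leq\Phi(s_t,a(s_t))-\Phi(s,a(s_t))\leq-t\int_XwJ+o(t).$$
Now $\mathcal L(s_t)\geq\mathcal L(s)$ implies
\begin{equation}\label{eq-EL}
\int_XwJ+2\int_{\{s>-1\}}\Theta\,d\ee\leq b\int_X\Theta\,d\mu.
\end{equation}

For vectors $u,N$ with $|N|\leq1$ we have
$$|u-N|\leq\tfrac12\big(1+|u-N|^2\big)\leq1+\langle u,u-N\rangle.$$
Apply this with $u=\nabla s$ and $N=\nabla d_i$, multiply by $p_i$ and sum. We obtain
\begin{equation}\label{eq-J}
\sum_ia_i|\nabla H_i|\leq J,\qquad \tfrac12P\leq J.
\end{equation}

\step{4} \emph{Applying the Sobolev inequality.} By H\"older's inequality and the last bound in \eqref{eq-bounds},
$$\int_XH_i^{1+\frac1n}\Theta^{-\frac1n}\,d\mu=\int_XH_iw\Big(\frac{wH_i}\Theta\Big)^{\frac1n}\leq(1+8\varepsilon)\,\|H_iw\|_{L^{n/(n-1)}}.$$
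Use \eqref{eq-sob} with $f=a_iH_i$, sum over $i$, and apply \eqref{eq-J}:
\begin{equation}\label{eq-sum}
\frac{c_n}{1+8\varepsilon}\int_X\Theta^{-\frac1n}\sum_ia_iH_i^{1+\frac1n}\,d\mu\leq\int_XwJ+\int_XU\,d\ee.
\end{equation}
We have $U\leq2\Theta$ everywhere, and $U\leq4h(-1)$ where $s\leq-1$. By \eqref{eq-EL}, the right side of \eqref{eq-sum} is at most $b\int\Theta\,d\mu+4h(-1)\,\ee(X)$. On the left side, $H_i^{1+1/n}\geq H_i^2$ and $\varepsilon P\leq U$ give
$$\Theta^{-\frac1n}\sum_ia_iH_i^{1+\frac1n}\geq U^{-\frac1{n+1}}(U-\varepsilon P)\geq\Theta-(\varepsilon P)^{\frac n{n+1}}.$$
Consequently
\begin{equation}\label{eq-last}
\Big(\frac{c_n}{1+8\varepsilon}-b\Big)\int_X\Theta\,d\mu\leq c_n\int_X(\varepsilon P)^{\frac n{n+1}}\,d\mu+4h(-1)\,\ee(X).
\end{equation}

\step{5} \emph{Letting $\varepsilon\to0$.} By \eqref{eq-bounds}, \eqref{eq-EL} and \eqref{eq-J}, $\int_XwP\leq8b$. So $\varepsilon P\to0$ in measure with respect to $w\,dy$, and hence with respect to $\mu$, which is absolutely continuous with respect to $w\,dy$. Since $\varepsilon P\leq4$ and $h(-1)\to0$, the right side of \eqref{eq-last} tends to zero. As $b<c_n$, we conclude that
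$$\tau:=\frac2\rho\int_X\Theta\,d\mu\longrightarrow0.$$

By \eqref{eq-mass} and Markov's inequality, the set $Y=X\cap\{s>\rho,\ \Theta\leq\tau\}$ has $\mu(Y)\geq\rho/2$. By absolute continuity, $\int_Yw$ is bounded below by a positive constant independent of $\varepsilon$. On the other hand, at each point of $Y$ some $d_i$ is less than $s$, so $\sum_iH_i\geq1/2$ there. Then \eqref{eq-bounds} gives
$$\frac1{2\tau}\int_Yw\leq\sum_i\int_X\frac{wH_i}\Theta\leq m(1+8\varepsilon).$$
This is impossible when $\tau\to0$.
\end{proof}

\begin{theorem}\label{thm-gap}
Suppose $V_M(1)\leq\lambda^n\omega_n$ with $0<\lambda<1$, and let $n\leq p\leq n+1$. Every smooth map $\kappa:X\to\RR^n$ with a stable zero satisfies $\|\nabla\kappa\|_{L^p(X)}\geq(1-\lambda)/2$.
\end{theorem}

\begin{proof}
Take the pair given by Proposition \ref{prop-pair}. By Proposition \ref{prop-radii}, and by \eqref{eq-sob} with $f=1$, the norms of $w$ in $L^{(n+1)/n}$ and in $L^{n/(n-1)}$ are both at most $2\ee(X)/(1-\lambda)$. The exponent $p'=p/(p-1)$ lies between these two, so the same bound holds in $L^{p'}$. Thus
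$$0<\ee(X)\leq\|\nabla\kappa\|_{L^p}\|w\|_{L^{p'}}\leq\frac2{1-\lambda}\,\|\nabla\kappa\|_{L^p}\,\ee(X).\qedhere$$
\end{proof}

\section{Partitions of unity with small energy}\label{sec-pou}

This section is independent of the previous two. We let random centers compete for each point of $M$, and share the point among the best $n+1$ of them. The gradient is large only where $n+2$ centers nearly tie. A tie is a condition of codimension $n+1$, which accounts for the restriction $p<n+1$.

\begin{theorem}\label{thm-pou}
Let $n<p<n+1$, $0<\alpha<1$ and $\ell>0$, with $V_M(7\ell)<\infty$. Then $M$ has a partition of unity with the properties listed in Theorem \ref{thm-D}.
\end{theorem}

\begin{proof}
Constants $C$ depend only on $n,p,\alpha$. Choose a maximal $\ell$-separated set $\{z_j\}$, and a Borel partition of $M$ into sets $A_j\subset\overline B_\ell(z_j)$. The balls $B_j=\overline B_{2\ell}(z_j)$ form a locally finite family.

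\step{1} \emph{A random partition of unity.} Take a Poisson process on $M\times(0,\infty)$ with intensity $dx\,dt$. Put
$$k(x,y)=\big(1-\dist(x,y)/\ell\big)_+^{p/\alpha},$$
and give a point $(x,t)$ of the process the \emph{score} $Y_{x,t}(y)=k(x,y)/t$ at $y$. Let $Y_1(y)\geq Y_2(y)\geq\cdots$ be the scores in decreasing order. Almost surely $Y_{n+3}$ is bounded away from zero on each compact set. So only finitely many points of the process take part in the top $n+3$ scores there.

Almost surely $Y_1>Y_{n+2}$ everywhere. Indeed, fix $x_1,\dots,x_{n+2}$. Their scores can be equal and positive at some point only if $(t_1,\dots,t_{n+2})$ lies in the image of
$$M\times(0,\infty)\to\RR^{n+2},\qquad(y,u)\mapsto\big(u\,k(x_i,y)\big)_i.$$
This map is locally Lipschitz, so its image is a null set. We may therefore define
$$\chi_j=\frac{\sum_{(x,t):\,x\in A_j}(Y_{x,t}-Y_{n+2})_+}{\sum_{(x,t)}(Y_{x,t}-Y_{n+2})_+}.$$
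These are Lipschitz functions with sum $1$. Each $\chi_j$ is supported in $B_j$, and at most $n+1$ of them are nonzero at any point.

\step{2} \emph{Expected energy.} Fix $y$ and let $Z=\int_Mk(x,y)\,dx$. The reciprocals $1/Y_1(y)<1/Y_2(y)<\cdots$ are the arrival times of a Poisson process of rate $Z$. The corresponding centers $x_1,x_2,\dots$ are independent of these times, and each has density $k(\cdot,y)/Z$. The ratio $Y_{n+2}/Y_1$ is distributed as the minimum of $n+1$ independent uniform variables on $[0,1]$. Hence $1-Y_{n+2}/Y_1<u$ with probability $u^{n+1}$ for $0<u<1$. Since $p<n+1$,
$$\EE\,(1-Y_{n+2}/Y_1)^{-p}\leq C.$$

Put $b_i=(1-\dist(x_i,y)/\ell)^{-1}$, so that $|\nabla Y_i|\leq C\ell^{-1}b_iY_1$. The denominator of $\chi_j$ is at least $Y_1-Y_{n+2}$. For almost every $y$ we thus have, almost surely,
$$|\nabla\chi|(y)\leq\frac C\ell\cdot\frac{b_1+\dots+b_{n+2}}{1-Y_{n+2}/Y_1}.$$
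By H\"older's inequality,
$$\EE\,b_i^p=\frac1Z\int_{B_\ell(y)}k(x,y)^{1-\alpha}\,dx\leq\Big(\frac{V_M(\ell)}Z\Big)^\alpha,$$
and $Z\geq2^{-p/\alpha}\vol B_{\ell/2}(y)$. So the integrand $e(y)=|\nabla\chi|^p(y)(\vol B_{\ell/2}(y))^\alpha$ of \eqref{eq-pou} satisfies
$$\EE\,e(y)\leq C_0\,\ell^{-p}\,V_M(\ell)^\alpha,\qquad C_0=C_0(n,p,\alpha).$$

\step{3} \emph{Controlling all balls at once.} Let $E=4C_0\ell^{-p}V_M(7\ell)^{1+\alpha}$. Given a compact set $K\subset M$, divide it into finitely many Borel cells of diameter at most $\ell$. Call two cells adjacent if their distance is at most $4\ell$, and put $X_c=E^{-1}\int_ce$ for each cell $c$.

The variable $X_c$ depends only on the points of the process with $\dist(x,c)<2\ell$. It is therefore independent of the family of all $X_{c'}$ with $c'$ not adjacent to $c$. The cell $c$ and its neighbors lie in a ball of radius $7\ell$, so the expectations of their variables add up to at most $1/4$. The cells meeting a given $B_j$ are pairwise adjacent. By Lemma \ref{lem-LLL}, some outcome satisfies $\int_{B_j\cap K}e\leq E$ for every $j$.

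Now let $K$ exhaust $M$. For each $j$ the resulting functions $\chi_j$ are eventually bounded in $W^{1,p}$, since the weight $(\vol B_{\ell/2}(y))^\alpha$ is bounded below on $B_j$. As $p>n$, a diagonal subsequence converges uniformly, and weakly in $W^{1,p}$, for every $j$. The limit is a partition of unity with the same bounds on supports and multiplicity. By weak lower semicontinuity it satisfies $\int_{B_j}e\leq E$ for all $j$.
\end{proof}

\section{Main Theorem}\label{sec-main}

The estimate \eqref{eq-pou} is weak where $M$ is thin. There we have volume to spare, and a conformal change of metric absorbs the weight.

\begin{theorem}\label{thm-final}
Let $0<\delta<1$ and $\beta<n+1$. Suppose $V_M(r)\leq(1-\delta)\omega_nr^n$ and $V_M(R)\leq\omega_nr^n(R/r)^\beta$. If $R/r$ is sufficiently large in terms of $n,\delta,\beta$, then $\UW_{n-1}(M)\leq R$.
\end{theorem}

\begin{proof}
Rescale so that $r=1$, and assume $R\geq28$. Fix $p$ with $\max(n,\beta)<p<n+1$, and then $\alpha>0$ with
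$$\alpha\leq\frac{p-n}n,\qquad\beta(1+\alpha)<p.$$
Constants $C$ now depend only on $n,\delta,\beta$.

\step{1} Let $v(y)=\vol B_2(y)$ and $\gamma=\delta\omega_n/2$. Choose a smooth positive function $\Omega$ with
$$1+\frac\gamma{2v}\leq\Omega^n\leq1+\frac\gamma v,$$
and let $\tilde g=\Omega^2g$. This metric is complete, and its unit balls are contained in those of $g$. For $y\in B_1(x)$ we have $v(y)\geq\vol B_1(x)$. Hence
$$\int_{B_1(x)}\Omega^n\leq\vol B_1(x)+\gamma\leq\lambda^n\omega_n,\qquad\lambda:=(1-\delta/2)^{1/n}.$$
So Theorem \ref{thm-gap} applies to $(M,\tilde g)$.

Apply Theorem \ref{thm-pou} to $(M,g)$ with $\ell=R/7$. Since $\Omega\geq1$ and $\ell/2\geq2$,
$$\Omega^{n-p}\leq\Omega^{-n\alpha}\leq(2v/\gamma)^\alpha\leq C\big(\vol B_{\ell/2}(y)\big)^\alpha.$$
It follows that for every $j$,
\begin{equation}\label{eq-small}
\int_{B_j}|\nabla\chi|_{\tilde g}^p\,d\!\vol_{\tilde g}=\int_{B_j}|\nabla\chi|^p\,\Omega^{n-p}\leq CR^{\beta(1+\alpha)-p}.
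\end{equation}
The right side tends to zero as $R\to\infty$.

\step{2} Regard $\chi$ as a map to the nerve $\mathcal N$ of the cover $\{\chi_j>0\}$. This is a locally finite complex of dimension at most $n$. Let $\Delta$ be an open $n$-simplex of $\mathcal N$. The set $O=\chi^{-1}(\Delta)$ is open and lies in one of the balls $B_j$. Identify $\Delta$ affinely with a fixed open simplex in $\RR^n$ which has barycenter $0$ and contains the closed ball of radius $5$. Then $\chi|_O$ becomes a map $\kappa:O\to\RR^n$ with $|\nabla\kappa|\leq C|\nabla\chi|$.

The set $\{|\kappa|\leq3\}$ is compact, so it is contained in a domain $X\subset O$. Approximate $\kappa$ on $X$ by a smooth map, uniformly and in $W^{1,p}$. If $R$ is large, then by \eqref{eq-small} and Theorem \ref{thm-gap} the approximation has no stable zero. So there is a continuous $\kappa':X\to\RR^n\setminus\{0\}$ with $|\kappa'-\kappa|<2$.

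Choose a continuous $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Replace $\kappa$ by
$$\kappa+\zeta(|\kappa|)(\kappa'-\kappa).$$
The new map still takes values in $\Delta$, agrees with $\kappa$ outside a compact subset of $O$, and misses the barycenter.

\step{3} Do this for every $n$-simplex, and then project radially away from the barycenters. The result is a continuous map from $M$ to the $(n-1)$-skeleton of $\mathcal N$. It sends each $y$ into the closed simplex spanned by $\{j:\chi_j(y)>0\}$. So if a point of $\mathcal N$ has positive $j$-th coordinate, its fiber lies in $B_j$. All fibers therefore have diameter at most $4\ell\leq R$.
\end{proof}

\begin{theorem}\label{thm-gromov}
If $\UW_{n-1}(M)=\infty$, then $V_M(r)\geq\omega_nr^n$ for all large $r$. If moreover $\beta_0:=\liminf_{R\to\infty}\log V_M(R)/\log R<n+1$, this holds for all $r>0$.
\end{theorem}

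\begin{proof}
If $\beta_0\geq n+1$, the first assertion is immediate. Otherwise choose $\beta_0<\beta<n+1$, and suppose $V_M(r)=(1-\delta)\omega_nr^n$ for some $r>0$ and $\delta>0$. There are arbitrarily large $R$ with $V_M(R)\leq\omega_nr^n(R/r)^\beta$. By Theorem \ref{thm-final} the width is finite, a contradiction.
\end{proof}

For manifolds that dominate a torus, Theorem \ref{thm-gap} can be applied directly.

\begin{corollary}\label{cor-geroch}
Let $M$ be closed, and suppose it admits a map to $T^n$ of nonzero integral or mod $2$ degree. Then for every $r>0$ the universal cover of $M$ contains an $r$-ball of volume at least $\omega_nr^n$.
\end{corollary}

\begin{proof}
Suppose not, and rescale so that $r=1$. By compactness there is $\lambda<1$ such that unit balls in every cover of $M$ have volume at most $\lambda^n\omega_n$. Pull back $\RR^n\to T^n$ by a smooth map of nonzero degree. We get a cover $\widehat M$ and a proper Lipschitz map $u:\widehat M\to\RR^n$ of the same degree.

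Let $L\geq1$ be a regular value of $|u|$, and set $X=\{|u|\leq L\}$. By degree theory $u/L$ has a stable zero on $X$, hence on its intersection with some component of $\widehat M$. But $\vol X\leq CL^n$, so $\int_X|\nabla(u/L)|^{n+1}\leq C/L$. For large $L$ this contradicts Theorem \ref{thm-gap}.
\end{proof}

\appendix
\section{A local lemma for Section \ref{sec-pou}}\label{sec-app}

A ball in $M$ may meet arbitrarily many cells, so we need a local lemma whose hypothesis involves only sums of expectations. The induction below follows \cite{EL}.

\begin{lemma}\label{lem-LLL}
Let $X_c\geq0$ be random variables indexed by the vertices of a finite graph. Let $N(c)$ consist of $c$ and its neighbors. Suppose that for each $c$, the variable $X_c$ is independent of the family $(X_{c'})_{c'\notin N(c)}$, and $\sum_{c'\in N(c)}\EE X_{c'}\leq1/4$. Then with positive probability, $\sum_{c\in Q}X_c<1$ for every clique $Q$.
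\end{lemma}

\begin{proof}
Write $X(Q)=\sum_{c\in Q}X_c$. For a set $A$ of vertices, let $W(A)$ be the minimum of $\prod_Q(1-X(Q))_+$ over all partitions of $A$ into cliques $Q$, with $W(\emptyset)=1$. Enlarging $A$ does not increase $W(A)$, since a partition can be extended by singletons.

Let $c\notin A$, and let $Q$ be the clique containing $c$ in an optimal partition of $A\cup\{c\}$. Then
$$W(A\cup\{c\})\geq(1-X(Q))_+\,W(A\setminus Q),\qquad W(A)\leq(1-X(Q)+X_c)_+\,W(A\setminus Q).$$
Since $Q\subset N(c)$, we get $W(A)-W(A\cup\{c\})\leq X_c\,W(A\setminus N(c))$. By independence,
\begin{equation}\label{eq-rec}
\EE W(A)-\EE W(A\cup\{c\})\leq\EE X_c\cdot\EE W(A\setminus N(c)).
\end{equation}

We claim that $\EE W(A\cup\{c\})\geq(1-2\EE X_c)\,\EE W(A)$, and argue by induction on $|A|$. Adding the vertices of $A\cap N(c)$ to $A\setminus N(c)$ one at a time, the inductive hypothesis gives
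$$\EE W(A)\geq\EE W(A\setminus N(c))\prod_{c'\in A\cap N(c)}(1-2\EE X_{c'})\geq\tfrac12\,\EE W(A\setminus N(c)).$$
The claim now follows from \eqref{eq-rec}.

Hence $\EE W(A)>0$ when $A$ is the whole vertex set. For this $A$, we have $W(A)=0$ as soon as some clique has $X(Q)\geq1$.
\end{proof}

\begin{thebibliography}{MPX13}

\bibitem[ABG24]{ABG} H. Alpert, A. Balitskiy and L. Guth, \emph{Macroscopic scalar curvature and codimension 2 width}, J. Topol. Anal. 16 (2024).

\bibitem[BI95]{BI} D. Burago and S. Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. 5 (1995).

\bibitem[BY23]{BY} A. Bernshteyn and J. Yu, \emph{Large-scale geometry of Borel graphs of polynomial growth}, arXiv:2302.04727.

\bibitem[CV26]{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.

\bibitem[EL75]{EL} P. Erd\H{o}s and L. Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets, North-Holland, 1975.

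\bibitem[Gro83]{Gr83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Gro86a]{Gr86} M. Gromov, \emph{Large Riemannian manifolds}, in Curvature and Topology of Riemannian Manifolds (Katata, 1985), Lecture Notes in Math. 1201, Springer, 1986.

\bibitem[Gro86b]{GrK} M. Gromov, \emph{Isoperimetric inequalities in Riemannian manifolds}, appendix to V. Milman and G. Schechtman, Asymptotic Theory of Finite Dimensional Normed Spaces, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem[Gut05]{Gu05} L. Guth, \emph{Lipschitz maps from surfaces}, Geom. Funct. Anal. 15 (2005).

\bibitem[Gut10]{Gu10} L. Guth, \emph{Metaphors in systolic geometry}, Proceedings of the International Congress of Mathematicians, Hyderabad, 2010.

\bibitem[Gut11]{Gu11} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. 173 (2011).

\bibitem[Gut17]{Gu17} L. Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. 9 (2017).

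\bibitem[Kno57]{Kn} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. 4 (1957).

\bibitem[KS26]{KS} A. Kumar and B. Sen, \emph{Urysohn width and macroscopic scalar curvature}, arXiv:2601.14669.

\bibitem[KZ26]{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem[MPX13]{MPX} G. Miller, R. Peng and S. C. Xu, \emph{Parallel graph decompositions using random shifts}, Proceedings of SPAA, 2013.

\bibitem[Mun66]{Mu} J. Munkres, \emph{Elementary Differential Topology}, Ann. of Math. Studies 54, Princeton, 1966.

\bibitem[Nab22]{Na} A. Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022).

\bibitem[Ope26]{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, github.com/openai/math.

\bibitem[Pap20]{Pa20} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020).

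\bibitem[Pap23]{Pa23} P. Papasoglu, \emph{Polynomial growth and asymptotic dimension}, Israel J. Math. 255 (2023).

\bibitem[SY79]{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).

\end{thebibliography}

\end{document}
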